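\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3.3cm,right=3.3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[linktocpage=true,colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Robust transitivity of endomorphisms]{Robust transitivity of endomorphisms on manifolds with split tangent bundle}
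\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for robust transitivity of maps with critical points, and use it to find all closed manifolds that carry a $C^1$-robustly transitive endomorphism. In dimension at least two, they are the manifolds whose tangent bundle has a proper nonzero subbundle. In dimension at least three, we also determine the homotopy classes and the $C^0$-closure of these maps. In particular, the three-sphere carries a robustly transitive endomorphism, which answers a question of Lizana, Potrie, Pujals and Ranter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $M$ be a closed connected smooth manifold of dimension $d$. An \textit{endomorphism} of $M$ is a $C^1$ map $f:M\to M$, possibly with critical points. It is \textit{transitive} if some forward orbit is dense, and \textit{robustly transitive} if every endomorphism $C^1$-close to it is transitive.

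Robust transitivity has topological consequences. Bonatti, D\'iaz and Pujals \cite{BDP} proved that a robustly transitive diffeomorphism has a dominated splitting. Lizana, Potrie, Pujals and Ranter \cite{LPPR} proved the same for robustly transitive maps with critical points, and deduced that spheres of even dimension carry no robustly transitive endomorphism. On surfaces, Lizana and Ranter \cite{LR} had shown that only the torus and the Klein bottle can occur, and that the action on first homology must have an eigenvalue of modulus greater than one. It is natural to ask how far these obstructions are from a complete list.

\begin{question}
Which closed manifolds, and which homotopy classes of self-maps, contain robustly transitive endomorphisms?
\end{question}

A particular case was singled out in \cite{LPPR}:

\begin{question}
Does $\mathbb S^3$ carry a robustly transitive endomorphism?
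\end{question}

The classical non-invertible examples are expanding maps \cite{Sh} and their deformations \cite{LP}. Examples with persistent critical points were found by Berger and Rovella \cite{BR}, by Iglesias, Lizana and Portela \cite{ILP}, and in higher dimension by Morelli \cite{Mo}. These constructions start from a map that already expands some directions, usually a linear map of a torus. A general manifold offers no such starting point. On $\mathbb S^3$, for instance, there is not even a partially hyperbolic diffeomorphism \cite{BI}.

Our first result answers both questions as far as manifolds are concerned.

\begin{theoalph}\label{thmA}
A closed connected manifold $M$ of dimension $d\ge2$ carries a robustly transitive endomorphism if and only if $TM$ has a subbundle $F$ with $0<\rank F<d$. In particular, every closed connected $3$-manifold carries one, and $\mathbb S^d$ carries one if and only if $d$ is odd.
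\end{theoalph}

Call a continuous map $g:M\to M$ \textit{admissible} if there is a subbundle $F\subset TM$, with $0<\rank F<d$, such that $g^*F$ is isomorphic to $F$. This depends only on the homotopy class of $g$. If $d\geq 2$ and $\chi(M)=0$, then every map is admissible, since $F$ can be taken to be a trivial line bundle.

\begin{theoalph}\label{thmB}
Let $d\ge3$ and let $g:M\to M$ be continuous.
\begin{enumerate}
\item $g$ is homotopic to a robustly transitive endomorphism if and only if it is admissible.
\item $g$ is a $C^0$-limit of robustly transitive endomorphisms if and only if it is admissible and chain transitive.
\end{enumerate}
In both cases the endomorphisms can be chosen smooth and robustly topologically mixing.
\end{theoalph}

Thus the homological obstruction of \cite{LR} belongs to dimension two. On a $3$-manifold there are robustly transitive maps homotopic to a constant, and others arbitrarily $C^0$-close to the identity. The necessity of admissibility follows quickly from \cite{BDP,LPPR}. The new part of both theorems is the converse.

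We follow the scheme by which de Jesus, Pi\~neyr\'ua and Roma\~na \cite{dJPR} obtained robustly transitive geodesic flows with conjugate points. It has two parts. The first is the \textit{SH} (``some hyperbolicity'') property of Pujals and Sambarino \cite{PS}, extended in \cite{Pi}: along suitable orbits, a tiny disc in the weak directions grows to a size that does not depend on the perturbation. The second is a mixing property at that fixed size. It is checked for the unperturbed system only, and it persists for topological reasons. The SH property also plays a central role in the recent work of Crovisier and Potrie \cite{CP} on diffeomorphisms with one-dimensional center.

With critical points, weak discs can be grown only in the past (Remark \ref{rem:collapse}). The resulting criterion is as follows; its terms are defined in Sections \ref{sec:prelim}--\ref{sec:criterion}.

\begin{theoalph}\label{thmC}
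Let $f$ be an endomorphism with an unstable cone field. Suppose that $f$ has the SH property at some scale, and that it spreads unstable discs at that scale. Then every endomorphism $C^1$-close to $f$ is topologically mixing.
\end{theoalph}

The covering condition in our version of the SH property is the one familiar from the blenders of Bonatti and D\'iaz \cite{BD}. The main work is to meet the hypotheses of Theorem \ref{thmC} in an arbitrary admissible homotopy class. In \cite{dJPR} they come from a nearby hyperbolic model. Here they are created by corrugations, in the manner of Nash \cite{Na} and Gromov \cite{Gr}. That maps transverse to a bracket-generating distribution are flexible is known \cite{Gr,Bh}. We need a quantitative form of this, which also controls the approximate kernel of the derivative, with constants independent of the map being corrugated. We prove it directly.

\subsection{Strategy of the proofs}
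Theorem \ref{thmA} reduces to Theorem \ref{thmB}. For the latter we start with a map $g$ and a bundle $F$ such that $g^*F\cong F$.
\begin{itemize}
\item[\textbf{Step 1}:] We perturb $F$ so that $E=F^\perp$ is bracket generating. Then there are tiny closed loops whose velocity has a prescribed direction modulo $E$.
\item[\textbf{Step 2}:] We superimpose such loops on a given map, at high frequency in the directions of $F$. The new map is $C^0$-close to the old one and expands a cone field around $F$. The cone field can be fixed before the map is chosen.
\item[\textbf{Step 3}:] We find disjoint discs, almost tangent to $E$, that together meet every unstable disc. We redefine $g$ on many parallel copies of them, so that each copy is strongly contracted towards a point of a fine net.
\item[\textbf{Step 4}:] We apply Step 2 without altering the map on these copies. They then provide both the SH property and the spreading of unstable discs, and Theorem \ref{thmC} applies.
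\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:prelim} recalls the known obstruction and collects elementary facts on distributions and cone fields. Section \ref{sec:SH} introduces the SH property for endomorphisms, and Section \ref{sec:criterion} proves Theorem \ref{thmC}. Section \ref{sec:proof} contains the construction and the proofs of Theorems \ref{thmA} and \ref{thmB}. Examples and questions are in Section \ref{sec:further}.

\section{Preliminaries}\label{sec:prelim}

We fix an embedding $M\subset\R^p$, with the induced Riemannian metric and distance $\dist$. Tangent vectors are regarded as vectors of $\R^p$, and $\pi$ denotes the nearest-point projection from a tubular neighborhood onto $M$. A set is \textit{$t$-dense} if every point of $M$ is at distance at most $t$ from one of its points.

\subsection{Transitivity and its obstruction}
A map $f$ is \textit{topologically mixing} if, for all nonempty open sets $U,V$, we have $f^n(U)\cap V\ne\emptyset$ for every large $n$. This implies transitivity. An \textit{$\eps$-chain of length $n\geq1$} for $g$ is a sequence $x_0,\dots,x_n$ with $\dist(g(x_j),x_{j+1})\le\eps$ for all $j<n$. The map $g$ is \textit{chain transitive} if any two points are joined by an $\eps$-chain, for every $\eps>0$.

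\begin{thm}[\cite{BDP}, \cite{LPPR}]\label{thm:dom}
Let $d\ge2$, and let $f$ be a robustly transitive endomorphism that is a diffeomorphism or has a critical point. Then there is a continuous subbundle $E\subset TM$, with $0<\rank E<d$, such that $Df(E)\subset E$ and $Df$ induces an isomorphism on $TM/E$ at every point.
\end{thm}

Both papers state the conclusion as the existence of a dominated splitting. The bundle $E$ is its weak bundle, which depends only on the forward orbit and is therefore defined on $M$.

\begin{cor}\label{cor:necessary}
If $d\geq 2$, every robustly transitive endomorphism is admissible.
\end{cor}

\begin{proof}
In the situation of Theorem \ref{thm:dom}, take $F=E^\perp\cong TM/E$. Otherwise $f$ is a covering with $m\ge2$ sheets. Then $\chi(M)=m\chi(M)$, so $\chi(M)=0$.
\end{proof}

\subsection{Non-integrable distributions}
Given a smooth splitting $TM=E\oplus F$ with $E=F^\perp$, we write $k=\rank F$. We denote by $P_y:\R^p\to F_y$ the orthogonal projection, and often omit the base point. The next lemma is a form of the standard fact that generic distributions are bracket generating; compare \cite{Lo}.

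\begin{lem}\label{lem:brackets}
Let $d\ge3$ and let $g$ be admissible. Then there is a smooth subbundle $F$ of rank $1\le k\le d-2$, with $g^*F\cong F$, and there are iterated Lie brackets $Z_1,\dots,Z_q$ of smooth sections of $E=F^\perp$, of lengths $s_l\ge2$, such that $PZ_1,\dots,PZ_q$ span $F$ at every point.
\end{lem}

\begin{proof}
If the given bundle has rank $d-1$, then $M$ has a line field and $\chi(M)=0$. In that case we replace the bundle by a trivial line subbundle. So we may assume $\rank E\ge2$. Small perturbations do not change the isomorphism class of $F$, so we may assume that $E$ is smooth and we are free to perturb it.

Take a chart $(w,z)\in\R^{d-k}\times\R^k$ in which $E$ is a graph over the $w$-directions. Then $E$ has sections $X=\partial_{w_1}+a\cdot\partial_z$ and $Y=\partial_{w_2}+b\cdot\partial_z$. By induction on $j\ge1$,
\[
\ad_X^jY=(\partial_{w_1}^jb+Q_j)\cdot\partial_z ,
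\]
where $Q_j$ is a polynomial in the coordinates of the $j$-jet of $(a,b)$ other than $\partial_{w_1}^jb$. Let $s=d+k$. By this triangular form, the map that sends the $s$-jet of $(a,b)$ to the $k\times s$ matrix with columns $\ad_X^jY$, $1\le j\le s$, is a submersion. Matrices of rank less than $k$ form a finite union of submanifolds of codimension at least $s-k+1>d$. By Thom's jet transversality theorem, a $C^\infty$-small perturbation supported in the chart makes the rank equal to $k$ on any given compact subset of the chart.

This condition is $C^s$-open, so we can treat one after another finitely many compact sets that cover $M$. Finally, multiply each pair $X,Y$ by a bump function equal to $1$ near the corresponding compact set.
\end{proof}

For such a splitting we fix smooth sections $\zeta_l$ of $F^*$ with
\begin{equation}\label{eq:dual}
v=\sum_{l=1}^q\zeta_l(v)\,PZ_l\qquad\text{for all }v\in F.
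\end{equation}

\begin{lem}\label{lem:loops}
There are $r_0>0$ and, for each $l$, maps $\gamma^l_{r,\theta}:M\to M$, jointly smooth in the point and in $(r,\theta)\in[-r_0,r_0]\times\R/\mathbb Z$, such that $\gamma^l_{0,\theta}=\gamma^l_{r,0}=\id$ and
\begin{equation}\label{eq:loop}
P_{\gamma^l_{r,\theta}(y)}\,\partial_\theta\gamma^l_{r,\theta}(y)=r^{s_l}\,P_yZ_l(y)+O(|r|^{s_l+1})
\end{equation}
uniformly in $y$ and $\theta$. Moreover $\gamma^l_{r,\theta}(y)-y$, $D\gamma^l_{r,\theta}-I$ and $\partial_\theta\gamma^l_{r,\theta}$ are $O(|r|)$.
\end{lem}

\begin{proof}
Write $Z=Z_l$ and $s=s_l$. By the commutator formula for flows \cite{MM}, there is a composition $T_r$ of finitely many maps $\exp(\pm rX)$, with each $X$ a section of $E$, such that
\[
T_r(y)=y-r^sZ(y)+O(|r|^{s+1}).
\]
Run these flows one after another during disjoint subintervals of $(0,1)$. This gives a smooth path $\beta_{r,\theta}(y)$, $\theta\in[0,1]$, from $y$ to $T_r(y)$. It is tangent to $E$, has speed $O(|r|)$, and is constant near $\theta=0$ and $\theta=1$. Set
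\[
\hat\gamma_{r,\theta}(y)=\beta_{r,\theta}(y)-\theta\,(T_r(y)-y),\qquad \gamma^l_{r,\theta}=\pi\circ\hat\gamma_{r,\theta}.
\]
Near $\theta=0$ and $\theta=1$, the path $\hat\gamma$ is affine, with the same velocity, and it passes through $y$ at both times. So it extends to a smooth loop. We have $\hat\gamma-\beta=O(|r|^s)$ and
\[
\partial_\theta\hat\gamma=\partial_\theta\beta+r^sZ(y)+O(|r|^{s+1})=O(|r|).
\]
The linear map $P_{\pi(x)}D\pi_x$ is Lipschitz in $x$ and equals $P_x$ for $x\in M$. Hence the left side of \eqref{eq:loop} equals $P_\beta\,\partial_\theta\hat\gamma+O(|r|^{s+1})$. Since $P_\beta\,\partial_\theta\beta=0$, we obtain \eqref{eq:loop}. The last assertion follows from smoothness and $\gamma^l_{0,\theta}=\id$.
\end{proof}

\subsection{Cone fields, unstable discs and plaques}\label{ss:cones}
Fix a smooth orthogonal splitting $TM=E\oplus F$ and $0<c\le1/5$. Put
\[
\cC=\{v\in TM:|Pv|\ge c|v|\},\qquad \kappa=10/c .
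\]
We call $\cC$ an \textit{unstable cone field} for $f$ if every nonzero $v\in\cC$ satisfies
\[
|P\,Df\,v|>c\,|Df\,v|\qquad\text{and}\qquad|Df\,v|>4|v| .
\]
This is a $C^1$-open condition on $f$.

Let $\sigma:N\to M$ be a $C^1$ immersion of a $k$-manifold without boundary, tangent to $\cC$. Give $N$ the induced length distance. A point of $N$ is \textit{$t$-deep} if the closed ball of radius $t$ around it is compact. This ball, which we identify with its image when convenient, is an \textit{unstable disc} of radius $t$. The notion depends on $\cC$ only.

If $\cC$ is an unstable cone field for $f$, then $f\circ\sigma$ is again an immersion tangent to $\cC$, and lengths are multiplied by at least $4$. So a $t$-deep point for $\sigma$ is $4t$-deep for $f\circ\sigma$, and the new disc is contained in the old one.

For $x\in M$, consider the exponential coordinates $(w,z)\in E_x\times F_x$. At $x$ we have $dz=P$. Hence, given $0<\delta_1\le c/2$, there is $R>0$ such that for every $x$ these coordinates are $2$-bi-Lipschitz on $B(x,R)$ and satisfy there
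\begin{equation}\label{eq:chart}
|dz(v)-Pv|\le\delta_1|v| .
\end{equation}
Fix such an $R$, and fix $0<\rho\le R/20$. The slice $\{w=0\}$ is tangent to $\cC$, so every point of $M$ is the center of an unstable disc of radius $\rho$.

A \textit{plaque} of radius $\lambda\le\rho$ is a set $\{|w-w_0|\le\lambda,\ z=z_0\}$ in one of these charts, contained in the open ball $B(x,R/2)$. Its \textit{center} is the point $(w_0,z_0)$.

By \eqref{eq:chart}, $|dz(v)|\ge\frac c2|v|$ on $\cC$. So $z$ is a local diffeomorphism on each unstable disc, and we have the following \textit{lifting property}. A segment of length $\ell$ in $F_x$ lifts to a path of length at most $2\ell/c$ in the disc, provided that paths of this length from the starting point stay in the disc and in the chart.

\begin{lem}\label{lem:cross}
Let $S$ be a plaque with center $a$ and radius $\lambda$, and let $0<t\le\lambda/\kappa$. Let $D$ be an unstable disc of radius at least $\kappa t/2$ whose center is within distance $t$ of $a$. Then $D$ meets $S$ at a point with $|w-w(a)|\le\kappa t$, whose distance in $D$ from the center is at most $\kappa t/2$.
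\end{lem}

\begin{proof}
Let $b$ be the center of $D$. The segment from $z(b)$ to $z(a)$ has length at most $2t$. It lifts to a path from $b$ of length at most $4t/c<\kappa t/2$. The endpoint is within $5t/c$ of $a$, so it satisfies $|w-w(a)|\le10t/c=\kappa t$.
\end{proof}

\section{SH property for endomorphisms}\label{sec:SH}

We keep the data of Subsection \ref{ss:cones}. For diffeomorphisms, the SH property asks for a good orbit in every strong leaf. For an endomorphism we use instead the freedom to choose preimages.

\begin{df}\label{df:SH}
An endomorphism $f$ has the \textit{SH property at scale} $\lambda\in(0,\rho]$ if there is a compact set $\cR\subset M$ such that:
\begin{enumerate}
\item every point of $\cR$ is the center of a plaque of radius $\lambda$ on which $\|\partial_wf\|\le1/(4\kappa)$;
\item $\tilde f(\cR)=M$ for every continuous map $\tilde f$ sufficiently $C^0$-close to $f$.
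\end{enumerate}
\end{df}

By (2), every point has a backward orbit in $\cR$. By (1), the preimages of a small ball along this orbit contain plaques that grow until they have radius $\lambda$. We use this one step at a time.

Given an immersion $\sigma$ tangent to $\cC$, let $K(\sigma)\subset M$ be the image of its set of $\rho$-deep points.

\begin{prop}\label{prop:halve}
Suppose that $\cC$ is an unstable cone field for $f$ and that $f$ has the SH property at scale $\lambda$. Then the following holds for every $\tilde f$ in a $C^1$-neighborhood of $f$. If $K(\sigma)$ is $t$-dense and $0<t\le\lambda/\kappa$, then $K(\tilde f\circ\sigma)$ is $t/2$-dense.
\end{prop}

\begin{proof}
Choose the neighborhood so that $\cC$ is an unstable cone field for $\tilde f$, that $\tilde f(\cR)=M$, and that $\|\partial_w\tilde f\|\le1/(2\kappa)$ on the plaques of Definition \ref{df:SH}.

Let $y\in M$. Take $a\in\cR$ with $\tilde f(a)=y$, and let $S$ be its plaque. Some $\rho$-deep point of $\sigma$ lies within $t$ of $a$. By Lemma \ref{lem:cross}, the unstable disc of radius $\rho$ around that point meets $S$ at a point $b$ with $|w(b)-w(a)|\le\kappa t$. The distance from $b$ to the center of the disc is at most $\kappa t/2\le\rho/2$. So $b$ is $\rho/2$-deep for $\sigma$, and hence $\rho$-deep for $\tilde f\circ\sigma$. Finally, $\dist(\tilde f(b),y)\le\kappa t/(2\kappa)=t/2$.
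\end{proof}

\begin{rem}\label{rem:collapse}
One cannot expect to grow weak discs forward in time. Near a critical point, a $C^1$-small perturbation makes the map affine and singular in charts. It then sends an open set into a submanifold of positive codimension, and all later images of this set have measure zero. For this reason we prove that unstable discs, by themselves, become dense.
\end{rem}

\section{Robust transitivity criterion}\label{sec:criterion}

\subsection{Mixing at a fixed scale}
Proposition \ref{prop:halve} improves density once a fixed threshold is reached. The next condition says that the unperturbed map reaches it with room to spare.

\begin{df}
The map $f$ \textit{spreads unstable discs at scale} $\lambda$ if there is $n_0\ge1$ such that $f^{n_0}(D)$ is $\lambda/(2\kappa)$-dense for every unstable disc $D$ of radius $\rho/2$.
\end{df}

\subsection{Proof of the transitivity criterion}
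We restate Theorem \ref{thmC} in a quantitative form.

\begin{thm}\label{thm:criterion}
Suppose that $\cC$ is an unstable cone field for $f$, that $f$ has the SH property at scale $\lambda$, and that $f$ spreads unstable discs at scale $\lambda$. Then for every $\tilde f$ in a $C^1$-neighborhood of $f$ and every nonempty open set $U$, there is $n_1$ such that $\tilde f^{\,n_1+n}(U)$ is $2^{-n}\lambda/\kappa$-dense for all $n\ge0$. In particular, $\tilde f$ is topologically mixing.
\end{thm}

\begin{proof}
Take $\tilde f$ in the neighborhood of Proposition \ref{prop:halve}, and so close to $f$ that $\dist(\tilde f^{n_0},f^{n_0})\le\lambda/(2\kappa)$ everywhere. Then $\tilde f^{n_0}(D)$ is $\lambda/\kappa$-dense for every unstable disc $D$ of radius $\rho/2$.

Let $\sigma$ be an immersion into $U$ tangent to $\cC$. For some $m$, the immersion $\tilde f^m\circ\sigma$ has a $\rho$-deep point. Let $D$ be the disc of radius $\rho/2$ around it. The points of $D$ are $\rho/2$-deep, so they are $\rho$-deep at all later times. With $n_1=m+n_0$, the set $K(\tilde f^{n_1}\circ\sigma)$ therefore contains $\tilde f^{n_0}(D)$ and is $\lambda/\kappa$-dense. Applying Proposition \ref{prop:halve} $n$ times shows that $K(\tilde f^{n_1+n}\circ\sigma)\subset\tilde f^{n_1+n}(U)$ is $2^{-n}\lambda/\kappa$-dense.
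\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec:proof}

In the first three subsections $d\ge3$, and $E$, $F$, $Z_l$, $\zeta_l$, $\gamma^l$ are as in Lemmas \ref{lem:brackets} and \ref{lem:loops}. The letters $C,C',C''$ denote constants, at least $1$, that depend only on these objects and on $M$.

\subsection{Existence of an unstable cone field}
Let $h:M\to M$ be smooth, and let $\Phi_x:F_x\to F_{h(x)}$ be a smooth field of linear isometries. Such a field exists whenever $h^*F\cong F$. Define $1$-forms on $M$ by $\xi_l(v)=\zeta_l(\Phi Pv)$. By \eqref{eq:dual}, for $v\in T_xM$,
\begin{equation}\label{eq:xi}
|\xi_l(v)|\le C|Pv|,\qquad \Phi Pv=\sum_{l=1}^q\xi_l(v)\,(PZ_l)(h(x)).
\end{equation}

\begin{df}
A \textit{$\delta$-phase system} for $(h,\Phi)$ is an open cover $U_0,\dots,U_{d+1}$ of $M$, together with smooth functions $\phi_{l,i}:U_i\to\R$ such that $\|d\phi_{l,i}-\xi_l\|\le\delta$ on $U_i$.
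\end{df}

Phase systems exist for every $\delta>0$, even with $U_0=\emptyset$. Take a fine triangulation. For $0\le i\le d$, let $U_{i+1}$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $i$-simplices. These stars are small and pairwise disjoint. On each of them take for $\phi_{l,i+1}$ a suitable linear function in a chart. The set $U_0$ is reserved for later use.

Given a phase system, let $(\chi_i)$ be a smooth partition of unity subordinate to $(U_i)$, and put
\[
\chi_{l,i}=\chi_i\Big(\sum_{m}\chi_m^{s_l}\Big)^{-1/s_l},\qquad\text{so that}\quad\sum_i\chi_{l,i}^{s_l}=1 .
\]
Enumerate the pairs $(l,i)$ as $j=1,\dots,J$, where $J=q(d+2)$, and write $\gamma^j$, $s_j$, $\phi_j$, $\chi^{}_{(j)}$ for $\gamma^l$, $s_l$, $\phi_{l,i}$, $\chi_{l,i}$. Given amplitudes $r_1,\dots,r_J\in(0,r_0]$ and a frequency $\Lambda>0$, define $h_0=h$ and
\begin{equation}\label{eq:corr}
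h_j(x)=\gamma^j_{r,\theta}\big(h_{j-1}(x)\big),\qquad r=r_j\chi_{(j)}(x),\quad\theta=\Lambda r_j^{-s_j}\phi_j(x).
\end{equation}
Outside the support of $\chi_{(j)}$ this means $h_j=h_{j-1}$. Each $h_j$ is smooth. We call $h_J$ the \textit{corrugation} of $h$.

\begin{prop}\label{prop:corr}
Let $\eps>0$. There are amplitudes $r_1,\dots,r_J$, with sum as small as we wish, and numbers $0<c\le1/5$ and $\delta>0$, with the following property. For every pair $(h,\Phi)$, every $\delta$-phase system for it, and every sufficiently large $\Lambda$, the corrugation $f=h_J$ is $\eps$-close to $h$, and $\cC=\{|Pv|\ge c|v|\}$ is an unstable cone field for $f$.
\end{prop}

Only the lower bound on $\Lambda$ depends on $h$, on $\Phi$ and on the phase system.

\begin{proof}
For the moment let $\delta\in(0,1)$ be arbitrary. Put $\|v\|_*=|Pv|+\delta|v|$ and $L_j=\Lambda^{-1}Dh_j$. Differentiating \eqref{eq:corr} gives
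\begin{equation}\label{eq:deriv}
L_jv=D\gamma^j\,L_{j-1}v+r_j^{-s_j}\,d\phi_j(v)\,\partial_\theta\gamma^j+\Lambda^{-1}r_j\,d\chi_{(j)}(v)\,\partial_r\gamma^j .
\end{equation}
Take $\Lambda$ so large that $L_0v$ and the last term of \eqref{eq:deriv} have norm at most $\delta|v|$. By \eqref{eq:xi}, $|d\phi_j(v)|\le C\|v\|_*$. If the amplitudes are small, then $\|D\gamma^j\|\le2$, and Lemma \ref{lem:loops} gives
\begin{equation}\label{eq:size}
|L_jv|\le B_j\|v\|_*,\qquad B_0=1,\quad B_j=2B_{j-1}+C'r_j^{1-s_j}+1 .
\end{equation}
The number $B_j$ depends only on $r_1,\dots,r_j$.

Now apply $P_{h_j(x)}$ to \eqref{eq:deriv}, where $j$ corresponds to $(l,i)$. Since $P_{\gamma^j(y)}D\gamma^j_y=P_y+O(r_j)$ on $T_yM$, the first term becomes $PL_{j-1}v$, with an error $O(r_jB_{j-1}\|v\|_*)$. By \eqref{eq:loop}, the second term becomes
\[
d\phi_j(v)\,\Big(\chi_{l,i}^{s_l}\,(PZ_l)(h_{j-1}(x))+O(r_j)\Big).
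\]
Here $\dist(h_{j-1},h)\le C(r_1+\dots+r_{j-1})$ and $|d\phi_j(v)-\xi_l(v)|\le\delta|v|$. Hence
\[
PL_jv=PL_{j-1}v+\chi_{l,i}^{s_l}\,\xi_l(v)\,(PZ_l)(h(x))+e_j,
\]
where
\[
|e_j|\le C'\big(r_jB_{j-1}+r_1+\dots+r_j\big)\|v\|_*+C'\delta|v| .
\]
Choose $r_1,r_2,\dots$ in this order, so small that $\dist(h_J,h)\le\eps$ and
\[
C'\sum_{j=1}^J\big(r_jB_{j-1}+r_1+\dots+r_j\big)\le\tfrac14 .
\]
This choice involves neither $h$ nor $\delta$. Summing over $j$, and using $\sum_i\chi_{l,i}^{s_l}=1$ and \eqref{eq:xi}, we get
\begin{equation}\label{eq:main}
|PL_Jv-\Phi Pv|\le\tfrac14\|v\|_*+C''\delta|v| .
\end{equation}

Finally set $c=1/(5B_J)$ and $\delta=c/(8C'')$. For $v\in\cC$ we have $C''\delta|v|\le\frac18|Pv|$ and $\|v\|_*\le\frac98|Pv|$. By \eqref{eq:main} and \eqref{eq:size},
\[
|PL_Jv|\ge\tfrac12|Pv|,\qquad|L_Jv|\le2B_J|Pv| .
\]
For $v\neq0$ it follows that $|P\,Df\,v|\ge|Df\,v|/(4B_J)>c|Df\,v|$ and $|Df\,v|\ge\frac12\Lambda c|v|$. The last quantity exceeds $4|v|$ when $\Lambda$ is large.
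\end{proof}

We also need to know the corrugation where only the phases of $U_0$ act and these phases are linear. Let $y\in M$, and let $\iota:\R^{d-k}\to E_y$ and $\jmath:\R^k\to F_y$ be linear isometries. For $\tau\in\R^k$, let $G_\tau$ be the composition, in increasing order of $j$, of the maps
\[
\gamma^l_{r_j,\ r_j^{-s_l}\zeta_l(\jmath\tau)},\qquad j\text{ corresponding to }(l,0),\quad 1\le l\le q .
\]
For $\eta>0$ define the \textit{model map}
\[
\Psi(w,\tau)=G_\tau\big(\exp_y(\eta\,\iota w)\big).
\]

\begin{lem}\label{lem:model}
If $\sum r_j$ is small enough, then $G_0=\id$, $\|DG_\tau\|\le2$ for all $\tau$, and the following holds. For all $\eta,\lambda>0$ there is $t>0$, independent of $(y,\iota,\jmath)$, such that every continuous map that is $t$-close to $\Psi$ on $\{|w|\le\lambda,\ |\tau|\le1\}$ sends this set over the closed ball $\bar B(y,t)$.
\end{lem}

\begin{proof}
The first two assertions follow from Lemma \ref{lem:loops}. At the origin, $\partial_w\Psi=\eta\iota$ has image $E_y$. By \eqref{eq:loop} and \eqref{eq:dual}, also at the origin,
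\[
P_y\,\partial_\tau\Psi=\sum_l\big(P_yZ_l(y)+O(r_j)\big)\,\zeta_l\circ\jmath=\jmath+O\Big(\sum r_j\Big).
\]
This map onto $F_y$ is invertible when $\sum r_j$ is small. So $\Psi$ is a local diffeomorphism at the origin.

The triples $(y,\iota,\jmath)$ form a compact set. Hence there is $t'>0$ such that every $\Psi$ has an inverse branch $\psi$ on $\bar B(y,t')$ with values in $\{|w|\le\lambda,\ |\tau|\le1\}$. If $\tilde\Psi$ is $t$-close to $\Psi$, then $\tilde\Psi\circ\psi$ is $t$-close to the identity on $\bar B(y,t')$. For $t$ small compared with $t'$, Brouwer's fixed point theorem shows that its image contains $\bar B(y,t)$.
\end{proof}

\subsection{Plaques that meet every unstable disc}
Let $c,\kappa,R,\rho$ be as in Subsection \ref{ss:cones}. For a plaque $S$, let $\frac12S$ be the concentric plaque of half the radius.

\begin{lem}\label{lem:catch}
There are pairwise disjoint plaques $S_1,\dots,S_N$ such that every unstable disc of radius $\rho/4$ meets some $\frac12S_i$.
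\end{lem}

\begin{proof}
Cover $M$ by finitely many balls $B(x_\nu,R/8)$. Suppose that we already have disjoint plaques that work for the discs centered in the first $\nu-1$ balls, and let $\Sigma$ be their union. Let $t_1\le\rho$ be a positive lower bound for the distances between these plaques, and put $t_0=ct_1/100$.

Every unstable disc $D$ of radius $\rho/4$ has a point $b'$, within $\rho/8$ of its center $b$ in $D$, such that $\dist(b',\Sigma)\ge t_0$. If $b$ itself does not work, then it is within $t_0$ of one of the plaques, say $S$. Work in the chart of $S$, and lift a segment of length $4t_0$ starting at $z(b)$. The lifted path has length at most $8t_0/c<t_1/12$. The $z$-coordinate of its endpoint $b'$ differs from that of $S$ by at least $2t_0$, so $\dist(b',S)\ge t_0$. Also $\dist(b',S)\le t_1/2$, so $b'$ is at distance at least $t_1/2$ from the other plaques.

Put $\lambda'=t_0/10$. In $B(x_\nu,R/4)$ choose finitely many points, with pairwise distinct $z$-coordinates in the chart at $x_\nu$, such that each point of this ball is within $\lambda'/(2\kappa)$ of one of them. The plaques of radius $\lambda'$ centered at these points are pairwise disjoint. Add to our family those that miss $\Sigma$.

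Let $D$ be centered in $B(x_\nu,R/8)$. Then $b'$ is within $\lambda'/(2\kappa)$ of the center of one of these plaques, say $S'$. All points of $S'$ are at distance less than $t_0$ from $b'$, so $S'$ misses $\Sigma$ and was added. By Lemma \ref{lem:cross}, the subdisc of $D$ of radius $\rho/8$ centered at $b'$ meets $\frac12S'$.
\end{proof}

\subsection{Existence of the SH property}
Fix $\eps_0>0$, depending only on $M$, such that balls of radius at most $20\eps_0$ are geodesically convex. Two maps that are $20\eps_0$-close are then homotopic.

\begin{thm}\label{thm:construction}
Let $d\ge3$ and $0<\eps\le\eps_0$. Let $g$ be admissible, and suppose that for some $n_0$ any two points are joined by an $\eps$-chain for $g$ of length exactly $n_0$. Then there is a smooth map $f$, with $\dist(f,g)\le20\eps$, that satisfies the hypotheses of Theorem \ref{thm:criterion}.
\end{thm}

\begin{proof}
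\textit{The constants.} Take the splitting given by Lemma \ref{lem:brackets}. We make the following choices, in this order.
\begin{enumerate}
\item Take $r_j,c,\delta$ from Proposition \ref{prop:corr}, with $\sum r_j$ small enough for Lemma \ref{lem:model}. This fixes $\cC$ and $\kappa$.
\item Take $\delta_1\le c/2$ with $C\delta_1\le\delta$, where $C$ is the constant in \eqref{eq:linphase} below. Take $R$ as in \eqref{eq:chart}. Take $\rho\le R/20$ such that $\dist(x,x')\le4\rho$ implies $\dist(g(x),g(x'))\le\eps$.
\item Take the plaques $S_i$ of Lemma \ref{lem:catch}. Let $a_i=(w_i,z_i)$ and $\lambda_i$ be their centers and radii, and put $\lambda=\frac12\min_i\lambda_i$.
\item Take $\eta\le1/(16\kappa)$ such that $2\eta\rho\le\min\{\delta_1,\eps,\lambda/(4\kappa)\}$, and such that $\|D\exp_y\|\le2$ on vectors of length at most $2\eta\rho$.
\item Take $t\le\min\{\eps,\lambda/(4\kappa)\}$ as in Lemma \ref{lem:model}, and a finite $t$-dense set $Y\subset M$.
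\end{enumerate}

\smallskip
\textit{The parallel copies.} For every $i$ and every $y\in Y$ with $\dist(y,g(a_i))\le3\eps$, choose a plaque
\[
S_{i,y}=\{|w-w_i|\le\lambda_i,\ z=z_{i,y}\}
\]
in the chart of $S_i$. We take the heights $z_{i,y}$ distinct and very close to $z_i$, so that all the $S_{i,y}$ are pairwise disjoint. By Lemmas \ref{lem:catch} and \ref{lem:cross}, we can also ensure the following:
\begin{itemize}
\item[$(*)$] For every unstable disc $D$ of radius $\rho/2$ there is an index $i$ such that $a_i$ is within $2\rho$ of the center of $D$, and the concentric subdisc of radius $3\rho/8$ meets every $S_{i,y}$.
\end{itemize}

\smallskip
\textit{The map $h$.} Choose thin, disjoint, contractible neighborhoods $N_{i,y}$ of the $S_{i,y}$. In the chart of $S_i$, identify the two factors isometrically with $\R^{d-k}$ and $\R^k$. For each pair $(i,y)$ choose an isometry $\iota:\R^{d-k}\to E_y$, and require that
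\begin{equation}\label{eq:h}
h(w,z)=\exp_y\big(\eta\,\iota(w-w_i)\big)\qquad\text{on }N_{i,y}.
\end{equation}
Near $S_{i,y}$, both this map and $g$ take values in the convex ball $B(g(a_i),5\eps)$. By interpolating and smoothing, we obtain a smooth map $h:M\to M$ that satisfies \eqref{eq:h} and $\dist(h,g)\le15\eps$. It is homotopic to $g$, so there is a field of isometries $\Phi_x:F_x\to F_{h(x)}$.

\smallskip
\textit{The phases.} On $N_{i,y}$ we have $\dist(h,y)\le2\eta\rho\le\delta_1$. Let $\jmath:\R^k\to F_y$ be an isometry, and let $\Phi'_x$ be the isometric factor in the polar decomposition of
\[
P_{h(x)}\circ\jmath\circ dz:F_x\to F_{h(x)} .
\]
By \eqref{eq:chart}, $\Phi'P-\jmath\circ dz=O(\delta_1)$. Choose $\jmath$ so that $\Phi^{-1}\Phi'$ has determinant $1$. Over a contractible neighborhood of $S_{i,y}$, the fields $\Phi$ and $\Phi'$ are then homotopic through isometries. After shrinking $N_{i,y}$ and modifying $\Phi$, we may thus assume that $\Phi=\Phi'$ on $N_{i,y}$. There the functions
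\[
\phi_{l,0}=\zeta_l\big(\jmath(z-z_{i,y})\big),
\]
with $\zeta_l$ taken at the point $y$, satisfy
\begin{equation}\label{eq:linphase}
\|d\phi_{l,0}-\xi_l\|\le C\delta_1\le\delta .
\end{equation}

Let $U_0=\bigcup N_{i,y}$, with these phases. Obtain $U_1,\dots,U_{d+1}$ and their phases from a fine triangulation, and remove from these sets compact neighborhoods $N'_{i,y}\subset N_{i,y}$ of the $S_{i,y}$. This is a $\delta$-phase system, and $\chi_{l,0}=1$ on each $N'_{i,y}$.

Let $f$ be the corrugation of $h$. Take $\Lambda$ so large that Proposition \ref{prop:corr} applies, and that each box $\{|w-w_i|\le\lambda_i,\ |z-z_{i,y}|\le1/\Lambda\}$ lies in $N'_{i,y}$ and is a union of plaques. Then $\dist(f,g)\le20\eps$, and $\cC$ is an unstable cone field for $f$. By \eqref{eq:corr},
\begin{equation}\label{eq:fmodel}
f(w,z)=\Psi\big(w-w_i,\ \Lambda(z-z_{i,y})\big)\qquad\text{on }N'_{i,y},
\end{equation}
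where $\Psi$ is the model map of $(y,\iota,\jmath)$. In particular, $f=h$ on $S_{i,y}$.

\begin{claim}\label{claim}
Let $\dist(g(x),x')\le\eps$, and let $D$ be an unstable disc of radius $\rho/2$ centered within $\rho$ of $x$. Then there is a plaque $S_{i,y}$ with $\dist(y,x')\le t$. Moreover, $f(D)$ contains an unstable disc of radius $\rho/2$ centered within $\lambda/(2\kappa)$ of $x'$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $i$ be given by $(*)$. Then $\dist(a_i,x)\le3\rho$, so $\dist(g(a_i),x')\le2\eps$. Take $y\in Y$ within $t$ of $x'$. Then $\dist(y,g(a_i))\le3\eps$, so $S_{i,y}$ is defined. By $(*)$ it contains a point $b$ of $D$ that is the center of a subdisc of radius $\rho/8$. The image of this subdisc contains an unstable disc of radius $\rho/2$ centered at $f(b)=h(b)$. Finally, $\dist(h(b),x')\le\eta\rho+t\le\lambda/(2\kappa)$.
\end{proof}

\textit{Spreading.} Let $D$ be an unstable disc of radius $\rho/2$ and let $x'\in M$. Join the center of $D$ to $x'$ by an $\eps$-chain of length $n_0$. Since $\lambda/(2\kappa)\le\rho$, we can apply Claim \ref{claim} at each step of the chain. We find that $f^{n_0}(D)$ has a point within $\lambda/(2\kappa)$ of $x'$. So $f$ spreads unstable discs at scale $\lambda$.

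\smallskip
\textit{The SH property.} Let $\cR$ be the union of the boxes
\[
Q_{i,y}=\{|w-w_i|\le\lambda,\ |z-z_{i,y}|\le1/\Lambda\}.
\]
Since $2\lambda\le\lambda_i$, each point of $Q_{i,y}$ is the center of a plaque of radius $\lambda$ inside $N'_{i,y}$. On this plaque, \eqref{eq:fmodel} and Lemma \ref{lem:model} give $\|\partial_wf\|\le4\eta\le1/(4\kappa)$.

Let $\tilde f$ be continuous and $t$-close to $f$. By \eqref{eq:fmodel} and Lemma \ref{lem:model}, $\tilde f(Q_{i,y})\supset\bar B(y,t)$. Every $x'\in M$ is the end of an $\eps$-chain, so it is within $\eps$ of some $g(x)$. By Claim \ref{claim}, applied to any unstable disc of radius $\rho/2$ centered at $x$, the point $x'$ lies in one of these balls. Hence $\tilde f(\cR)=M$, and $f$ has the SH property at scale $\lambda$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Admissibility is necessary in both parts, by Corollary \ref{cor:necessary} and homotopy invariance. If $f$ is transitive and $\eps$-close to $g$, then orbit segments of $f$ provide $2\eps$-chains for $g$ between any two points. So chain transitivity is necessary in (2).

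Let $g$ be admissible and chain transitive. Since $M$ is connected, $g$ is chain mixing \cite{RW}: for every $\eps>0$ there is $n_0$ such that any two points are joined by an $\eps$-chain of length exactly $n_0$. Theorems \ref{thm:construction} and \ref{thm:criterion} give a smooth, robustly mixing map within $20\eps$ of $g$. This proves (2).

Now let $g$ be any admissible map. Choose finitely many disjoint small closed balls such that the $\eps_0$-neighborhood of each point of $M$ contains one of them. After a homotopy, $g$ is constant on each ball. By the Hahn--Mazurkiewicz theorem, there is a surjective path $\beta:[0,1]\to M$ that starts at this constant value. Identify the ball with the unit ball, and replace $g$ on it by $x\mapsto\beta(1-|x|)$. The new map $g'$ is homotopic to $g$ and sends each of the balls onto $M$. So any two points are joined by an $\eps_0$-chain for $g'$ of length $2$. Theorems \ref{thm:construction} and \ref{thm:criterion} give a smooth, robustly mixing map homotopic to $g'$. This proves (1).
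\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The condition is necessary by Corollary \ref{cor:necessary}. If it holds, then the identity is admissible, and for $d\ge3$ we apply Theorem \ref{thmB}. For $d=2$, the manifold is the torus or the Klein bottle. Both carry expanding maps, and these are robustly transitive \cite{Sh}.

Manifolds of odd dimension have a nowhere vanishing vector field, and the circle has expanding maps. The tangent bundle of a sphere of positive even dimension has nonzero Euler class, and so it has no proper nonzero subbundle. This gives the last assertion.
\end{proof}

\section{Further comments and results}\label{sec:further}

Theorem \ref{thmB} turns the existence problem into a question about vector bundles. Here are some cases where the answer is immediate.

\begin{cor}
Let $M$ be closed and connected, of dimension at least three.
\begin{enumerate}
\item $M$ carries a robustly transitive map homotopic to a constant if and only if $\chi(M)=0$. In that case every homotopy class contains one.
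\item If $M$ carries a robustly transitive endomorphism, then the identity is a $C^0$-limit of robustly mixing ones.
\item Every product of two closed connected manifolds of positive dimension carries a robustly transitive endomorphism.
\end{enumerate}
\end{cor}

\begin{proof}
A constant map is admissible exactly when $TM$ has a trivial subbundle of positive rank, that is, when $\chi(M)=0$. For (2), the identity of a connected manifold is chain transitive, and it is admissible by Theorem \ref{thmA}. Item (3) follows from Theorem \ref{thmA}.
\end{proof}

Thus the Euler characteristic is not an obstruction by itself: $\mathbb S^2\times\mathbb S^2$ has robustly transitive maps. On the other hand, $\mathbb{CP}^2$ has none. It has no line field, and a splitting into two plane fields would write its Pontryagin number $3$ as a sum of two squares.

The hypothesis $d\ge3$ in Theorem \ref{thmB} is necessary, by \cite{LR}. In the proof it is used to obtain a weak bundle of rank at least two, so that the loops of Lemma \ref{lem:loops} exist.

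Our construction gives no control on the critical set, and it says nothing about diffeomorphisms or coverings. The obstruction in Theorem \ref{thm:dom} relies on $C^1$ perturbations. We end with the two questions that these limitations suggest.

\begin{question}
Which isotopy classes of non-invertible self-coverings contain robustly transitive maps without critical points?
\end{question}

\begin{question}
For $r\ge2$, can a manifold whose tangent bundle does not split, other than the circle, carry a map all of whose $C^r$-small perturbations are transitive?
\end{question}

\end{document}
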